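\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}\newcommand{\e}{\mathbf e}\newcommand{\bP}{\mathbf P}
\newcommand{\cD}{\mathcal D}\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}
\newcommand{\sS}{\mathsf S}\newcommand{\dd}{\mathfrak d}
\newcommand{\hx}{\hat x}\newcommand{\hy}{\hat y}\newcommand{\hW}{\widehat W}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\hgt}{ht}

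\title{Modular Properties of Non-Stationary Ruijsenaars Functions:\\
A Kac--Peterson Formula for Arbitrary $q$ and $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At a dominant weight of level $K$ the non-stationary Ruijsenaars function becomes a theta function, which deforms a character of $\widehat{\mathfrak{sl}}_N$ as a Macdonald polynomial deforms a Schur function. We determine, up to an overall scalar, how these affine Macdonald polynomials transform under $\tau\mapsto-1/\tau$. The result holds for every rank and level, with $q$ and $t$ independent. The entries of the transformation matrix are again values of the non-stationary Ruijsenaars function, taken at a new pair of elliptic parameters. They deform the $S$-matrix of refined Chern--Simons theory. We prove that their series converge and obey a deformation of the relation $S=TSTST$.

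\medskip\noindent
{\it Key words:} affine Macdonald polynomials; Ruijsenaars systems; modular transformations; affine Laumon spaces
\end{abstract}

\section{Introduction}

Shiraishi's non-stationary Ruijsenaars function \cite{S} is an explicit power series which extends the asymptotically free eigenfunctions of the Macdonald operators \cite{NS} to the affine root system of type $A$. It depends on Macdonald's parameters $q,t$ and on two elliptic parameters $p,\kappa$. Langmann, Noumi and Shiraishi \cite{LNS} rewrote it as a sum over periodic matrices and proved convergence in a restricted domain. They also asked how it is related to the work of Felder and Varchenko on the $q$-deformed KZB heat equation \cite{FV1,FV2}. Later studies include its wall-crossing behaviour \cite{OS} and its limit $t\to0$ \cite{DK}. A main discovery of Felder and Varchenko was a modular symmetry, and nothing of this kind is visible in a power series in $p$.

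For $t=q$ and dominant integral weights the series gives affine characters \cite{S}, whose modular transformations were found by Kac and Peterson \cite{KP}. Macdonald deformations of these characters were first proposed by Etingof and Kirillov \cite{EK}. In the limit $q\to1$, $t=q^k$ with integer $k$, the transformation matrix is made of Macdonald polynomials at roots of unity \cite{EK,Ki}. The closest predecessor of our result is \cite[Section~4]{FV3}, which treats $q\ne1$ for $N=2$ and $t=q^2$. There the matrix depends on $\tau$ and consists of values of an elliptic hypergeometric integral, and the same picture is predicted for all $N$ when $t$ is a positive power of $q$. That method needs a finite-dimensional integral representation, which is not available for general $t$. From another direction, Arthamonov and Shakirov \cite{ArS} found for $N=K=2$ an elliptic deformation of the modular matrices of refined Chern--Simons theory \cite{AS}, and conjectured that it is related to affine Laumon spaces; see also \cite{Sh}.

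In this paper we find the modular transformation for all $N$, all levels $K$, and independent $q$ and $t$ (Theorem~\ref{thm}). The transformation matrix is given by the non-stationary Ruijsenaars series itself. As a consequence we obtain, for all $N$ and $K$, an elliptic deformation of the refined Chern--Simons relation $S=TSTST$ (Corollary~\ref{cor}). We do not evaluate the overall scalar factor in the transformation formula.

The formula is transcendental in $t$, so it cannot be obtained from integer powers $t=q^{m+1}$ by rational interpolation. Our key observation is that the affine Macdonald polynomials are holomorphic across $q=1$ for fixed $t$, although the individual terms of their series have poles accumulating there. The curves $t=q^{m+1}$ accumulate at $q=1$, and the identity theorem applies. On these curves we use affine versions of Chalykh's Baker--Akhiezer functions \cite{C}. We borrow the cancellation of residues from \cite{EV,CE}, the form of the integral identity and its discretization from \cite{FV2,FV3}, and the removal of poles in sums over a Weyl group from the theory of Harish-Chandra series \cite{HO}. None of the conjectures in \cite{S,LNS} is assumed.

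\medskip\noindent{\bf Notation:} The integers $N\ge2$ and $K\ge1$ are fixed. We write $\e(z)=\exp(2\pi{\rm i}z)$, $(z;q)_n=\prod_{j=0}^{n-1}(1-q^jz)$ and
\[
p=\e(\tau),\quad \kappa=\e(\sigma),\quad q=\e(\eta),\quad t=\e(\gamma),\quad X_i=\e(x_i),\quad s_i=\e(y_i).
\]
Let $\h=\{x\in\C^N\mid\sum x_i=0\}$, with the standard bilinear product $x\cdot y$ and $x^2=x\cdot x$. The roots $\alpha$, the lattices $Q\subset P\subset\h_\R$, the Weyl group $W=S_N$ and the Weyl vector $\rho$ are those of $\mathfrak{sl}_N$. We let $P_K$ be the set of dominant $\lambda\in P$ with $\lambda_1-\lambda_N\le K$. For $\Im\tau>0$ put
\[
\vartheta(z;\tau)=2\sin(\pi z)\prod_{n\ge1}(1-p^n\e(z))(1-p^n\e(-z)),\qquad D(x;\tau)=\prod_{\alpha>0}\vartheta(\alpha\cdot x;\tau).
\]
The sign $\propto$ denotes equality up to a factor independent of the variables in $\h$ and of the weights. For example,
\begin{equation}\label{theta}
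\vartheta(z/\tau;-1/\tau)\propto\e(z^2/2\tau)\vartheta(z;\tau),\qquad D(x/\tau;-1/\tau)\propto\e(Nx^2/2\tau)D(x;\tau).
\end{equation}
The letter $C$ denotes constants that may change from line to line.

\section{Prerequisites}

We collect what is needed about the finite-rank functions (Section~\ref{s:trig}) and about their non-stationary version (Section~\ref{s:ns}).

\subsection{Trigonometric case}\label{s:trig}

For $n$ variables let
\begin{gather}
f_n=\sum_\theta\prod_{k=1}^n\Big(\psi_k\prod_{i<k}(X_k/X_i)^{\theta_{ik}}\Big),\label{fn}\\
\psi_k=\prod_{i<j\le k}\frac{(tY_j/Y_i;q)_{\theta_{ik}}}{(qY_j/Y_i;q)_{\theta_{ik}}}
\prod_{i\le j<k}\frac{(q^{1-\theta_{jk}}Y_j/tY_i;q)_{\theta_{ik}}}{(q^{-\theta_{jk}}Y_j/Y_i;q)_{\theta_{ik}}}.\label{psik}
\end{gather}
The sum is over arrays $(\theta_{ik})_{i<k}$ of nonnegative integers. In $\psi_k$ we have $Y_i=\e(y^{(k)}_i)$, where $y^{(k)}_i=y_i-\eta d_{ki}$ and $d_{ki}=\sum_{l>k}\theta_{il}$. We call $y^{(k)}=(y^{(k)}_i)_{i\le k}$ the $k$th row. The function
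$\Phi_n(x|y)=\e\big(\sum_ix_i(y_i+i\gamma)/\eta\big)f_n$
is the unique asymptotically free eigenfunction of the Macdonald operators \cite{NS}. Two specializations will be used.

\smallskip\noindent{\bf (F1)} If $y_i=\eta\nu_i-i\gamma$ with $\nu$ dominant integral, then $\Phi_n$ is the Macdonald polynomial $P_\nu$. The nonzero terms have interlacing rows $\nu_i^{(k)}=\nu_i-d_{ki}$, and $\psi_k$ is the branching coefficient of \cite[VI, (6.24)]{M}. It is a product over the $i$ with $\theta=\theta_{ik}>0$ of factors
\begin{equation}\label{branch}
\binom{\theta+g}{g}_{\!q}\frac{(t;q)_g}{(q^\theta t;q)_g}\prod_{l=1}^{k-i-1}\prod_a\frac{b(a,l)}{b(a+\theta,l)},\qquad b(a,l)=\frac{1-q^at^{l+1}}{1-q^{a+1}t^l}.
\end{equation}
Here $g=\nu^{(k-1)}_i-\nu^{(k)}_{i+1}$, and $a$ takes $\nu^{(k-1)}_{i+l}-\nu^{(k)}_{i+l+1}$ nonnegative integer values.

\smallskip\noindent{\bf (F2)} If $t=q^{-m}$ with $m\ge1$, then $\theta_{ik}\le m$ in all nonzero terms. Put
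\[
\Delta_n(y)=\prod_{i<j}\e\big(m(y_i-y_j)/2\big)(qs_j/s_i;q)_m .
\]
Up to a constant and an exponential of $\sum x_i$, the product $\Delta_n\Phi_n$ is the normalized Baker--Akhiezer function of \cite{C}, \cite[Section~3]{CE}. It is invariant under simultaneous permutations of $x$ and $y$. It is also unchanged by $x_i\leftrightarrow x_j$ at points where $x_i-x_j=k\eta$, $1\le k\le m$.

\subsection{Non-stationary case}\label{s:ns}

\begin{Definition}\label{def:f}
Extend $x,y\in\h$ by $x_{i+N}=x_i+\tau$ and $y_{i+N}=y_i+\sigma$. The non-stationary Ruijsenaars function $f=f(x,\tau|y,\sigma|\eta,\gamma)$ is given by \eqref{fn}--\eqref{psik} with $n=N$, where $i,j$ now range over $\Z$, $\theta_{i+N,k+N}=\theta_{ik}$, and $\theta_{ik}=0$ for $k\gg i$.
\end{Definition}

This is the series $f_{N,\infty}$ of \cite[Definition~3.1]{LNS} with its factors grouped by columns. By \cite[Theorem~3.2]{LNS} it is Shiraishi's function in rescaled variables. It is invariant under the cyclic shift $(x_i,y_i)\mapsto(x_{i+1},y_{i+1})$.

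To describe affine roots we use vectors $\hx=(x,\tau,\dot x)$ and $\hy=(y,\sigma,\dot y)$ in $\h\oplus\C^2$, with the form $(\hx,\hy)=x\cdot y-\tau\dot y-\sigma\dot x$. A real root is a vector $a=(\alpha,0,-n)$, and we write $a(x)=(a,\hx)=\alpha\cdot x+n\tau$. The positive roots are those with $a(x)=x_j-x_i$, $i<j$, and they have height $\hgt a=j-i$. The simple roots are $a_i(x)=x_{i+1}-x_i$, their sum is $\delta$, and $R_+$ is the set of positive real roots. The reflections $w_a\hx=\hx-(a,\hx)a$ generate the affine Weyl group $\hW$, which acts on $x$ as $W\ltimes\tau Q$. The vector $\hat\rho=(\rho,-N,0)$ satisfies $(\hat\rho,a)=-\hgt a$.

With $X^\beta=\e(\beta(x))$ and $s^\beta=\e(\beta(y))$ we have $f=\sum f_\beta X^\beta$, where $\beta$ runs over the nonnegative integer combinations of the $a_i$. If $\hgt\beta=n$, then $f_\beta$ is a sum of $e^{O(\sqrt n)}$ terms, since the arrays $\theta$ correspond to $N$-tuples of partitions. Each term has $O(\sqrt n)$ nonzero $\theta_{ik}$ per period, and is a product of $2n$ factors
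\begin{equation}\label{factor}
\big(1-(t/q)^{\pm1}z\big)/(1-z),\qquad z\in q^\Z s_j/s_i,\quad 0\le j-i\le n .
\end{equation}

\begin{Lemma}\label{lem:poles}
The coefficient $f_\beta$ is a Laurent polynomial in $q$, $t$, $s^{a_1},\dots,s^{a_N}$ divided by a product of factors $1-q^k$, $1-\kappa^k$ and $1-q^ks^a$, with $k\ge1$ and $a\in R_+$.
\end{Lemma}

\begin{proof}
By \cite[Section~3]{S}, $f_\beta$ is a monomial times the equivariant Euler characteristic $\sum_j(-t/q)^j\chi(\Omega^j)$ of the affine Laumon space of degree $\beta$. This space is a chainsaw quiver variety and is projective over the affine quotient \cite[Section~2]{FR}. The coordinate ring of the quotient is generated by traces of closed paths and by paths between framing vertices \cite{LP}. The former have weights $q^k\kappa^l\ne1$ with $k,l\ge0$. The latter have weights $q^ks^a$ with $k\ge1$ and $a$ a positive root. The cohomology groups are finitely generated modules over this ring, so the denominator is a product of factors $1-(\text{such a weight})$.

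It remains to exclude $1-q^k\kappa^l$ with $k,l\ge1$. In \eqref{psik}, for $j=i+lN$ we have $d_{kj}=d_{k-lN,i}\ge d_{ki}+\theta_{ik}$. So $\kappa^l$ occurs in denominators only with nonpositive powers of $q$.
\end{proof}

\section{Results on affine Macdonald polynomials}

We introduce the affine Macdonald polynomials and state their analytic properties (Section~\ref{s:def}). We then give their modular transformation (Section~\ref{s:mod}).

\subsection{Definition and convergence}\label{s:def}

\begin{Definition}
For dominant $\lambda\in P$ let $y_\lambda=\eta\lambda+\gamma\rho$ and
\[
P_\lambda(x;\tau,\sigma,\eta,\gamma)=\e(\lambda\cdot x)f(x,\tau|y_\lambda,\sigma|\eta,\gamma),\qquad \bP_\lambda=b_\lambda P_\lambda,
\]
where, with $h=j-i$ and $n=\lambda_i-\lambda_j$,
\begin{equation}\label{b}
b_\lambda=\e\big((\eta-\gamma)\lambda\cdot\rho\big)\prod_{1\le i<j\le N}\prod_{l\ge0}
\frac{(t^h\kappa^{-l};q)_n\,(q^{1-n}t^{-h-1}\kappa^{-l-1};q)_n}{(qt^{h-1}\kappa^{-l};q)_n\,(q^{-n}t^{-h}\kappa^{-l-1};q)_n}.
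\end{equation}
For $\lambda\in P_K$ and $\sigma=-K\eta-N\gamma$ we call $P_\lambda$ an \emph{affine Macdonald polynomial of level $K$}. Its normalized version is
\[
\chi_\lambda(x;\tau,\eta,\gamma)=\e\big((\tau+N\gamma-N\eta)h_\lambda\big)\,\bP_\lambda(x;\tau,\sigma,\eta,\gamma),\qquad
h_\lambda=\frac{\eta\lambda^2+2\gamma\lambda\cdot\rho}{2(K\eta+N\gamma)} .
\]
\end{Definition}

This is the specialization considered in \cite{S}. At level $K$ all factors in the product \eqref{b} have the form $1-q^it^j$ with $i,j\ge0$, and those with $j=0$ combine into a $q$-multinomial coefficient. Thus for $\Im\gamma>0$ the ratio $\chi_\lambda/P_\lambda$ is holomorphic and nonzero if $\Im\eta>0$, and also if $\eta$ is small.

\begin{Proposition}\label{prop:P}
{\rm(a)} For generic $\kappa$, each coefficient of $P_\lambda$ as a series in $p$ is a finite $W$-invariant combination of exponentials $\e(\nu\cdot x)$. The coefficients are rational in $q,t,\kappa$ and regular at $\kappa=\infty$.

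Now let $\lambda\in P_K$ and $\sigma=-K\eta-N\gamma$.

{\rm(b)} For $\tau,\eta,\gamma$ in the upper half-plane, $P_\lambda$ converges locally uniformly to a $W$-invariant theta function of level $K$. That is, it is $Q$-periodic and $P_\lambda(x+\tau\nu)=\e(-K\nu\cdot x-K\tau\nu^2/2)P_\lambda(x)$ for $\nu\in Q$. For small $p$ the $P_\lambda$ form a basis of the space of such functions.

{\rm(c)} For $\tau,\gamma$ in a compact subset of the upper half-plane, $P_\lambda$ extends holomorphically to a neighbourhood of $\eta=0$. Its value $P^0_\lambda(x;\tau)$ at $\eta=0$ does not depend on $\gamma$.

{\rm(d)} As $\eta/\gamma\to0$ through positive values, $P_\lambda\to P_\lambda^0$. The convergence is locally uniform in $x,\tau$, and uniform for bounded $\gamma$ in a closed subsector of the upper half-plane.
\end{Proposition}
\noindent(See Appendix~\ref{app:P} for the proof.)

\subsection{Modular transformation}\label{s:mod}

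From now on $\sigma=-K\eta-N\gamma$ unless stated otherwise. Clearly $\chi_\lambda(x;\tau+1,\eta,\gamma)=\e(h_\lambda)\chi_\lambda(x;\tau,\eta,\gamma)$. For $\tau\mapsto-1/\tau$ we work on the domain where both sides are defined,
\[
\cD=\{(\tau,\eta,\gamma)\mid \tau,\ \eta,\ \gamma,\ \eta/\tau,\ \gamma/\tau\text{ have positive imaginary parts}\}.
\]
On $\cD$ put
\[
r=-\eta/\sigma,\qquad p'=\e(1/\sigma),\qquad\kappa'=\e(\tau/\sigma).
\]
Then $|p'|,|\kappa'|<1$, and $r$ ranges over $\cR=\C\setminus\big((-\infty,0]\cup[1/K,\infty)\big)$. This corresponds to all couplings $\gamma/\eta\notin(-\infty,0]$.

\begin{Definition}
For $\lambda,\mu\in P_K$ let
\begin{equation}\label{Sigma}
\Sigma_{\lambda\mu}(r;p',\kappa')=\bP_\lambda\Big(\frac{y_\mu}\sigma;\frac1\sigma,-\frac\tau\sigma,-\frac\eta\sigma,-\frac\gamma\sigma\Big)\,D\Big(\frac{y_\mu}\sigma;\frac1\sigma\Big).
\end{equation}
\end{Definition}

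Here $q,t,p,\kappa$ are replaced by $\e(r)$, $\e((1-Kr)/N)$, $p'$, $1/\kappa'$, and $y_\mu/\sigma=-r\mu-(1-Kr)\rho/N$. By Proposition~\ref{prop:P}(a), $\Sigma_{\lambda\mu}$ is a formal power series in $p',\kappa'$ whose coefficients are meromorphic functions of $r$. The constant term of $\Sigma_{0\mu}$ is $\prod_{\alpha>0}2\sin(\pi\alpha\cdot y_\mu/\sigma)$, which is nonzero for $0\le r<1/K$.

Our main result is the following.

\begin{Theorem}\label{thm}
There are meromorphic functions $C$ and $\sS_{\lambda\mu}$ on $\cD$ such that
\begin{equation}\label{main}
\e\Big(-\frac{Kx^2}{2\tau}\Big)\,\chi_\lambda\Big(\frac x\tau;-\frac1\tau,\frac\eta\tau,\frac\gamma\tau\Big)=C\sum_{\mu\in P_K}\sS_{\lambda\mu}\,\chi_\mu(x;\tau,\eta,\gamma)\qquad(\lambda\in P_K)
\end{equation}
and
\begin{equation}\label{main2}
\sS_{\lambda\mu}=\Sigma_{\lambda\mu}(r;p',\kappa')/\Sigma_{00}(r;p',\kappa')
\end{equation}
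in the following sense. For every $r\in\cR$ outside a discrete subset of $\cR$, the power series on the right of \eqref{main2} converges near $p'=\kappa'=0$. Its sum equals $\sS_{\lambda\mu}$ at all points of $\cD$ with this $r$ and with $p',\kappa'$ sufficiently small.
\end{Theorem}

Each slice $r={\rm const}$ of $\cD$ is connected and contains points with arbitrarily small $p',\kappa'$. So the theorem determines $\sS$ on all of $\cD$ by analytic continuation.

\begin{Remark}
For $t=q$ one has $b_\lambda=1$, and $P_\lambda D$ is proportional to the Weyl numerator. Then \eqref{Sigma} is proportional to the Kac--Peterson matrix $\sum_{w\in W}\sgn(w)\e\big(-w(\lambda+\rho)\cdot(\mu+\rho)/(K+N)\big)$. For general $t$, the constant term of \eqref{Sigma} is, up to diagonal matrices, the matrix of values $P_\lambda(q^{-\mu}t^{-\rho};q,t)$ of Macdonald polynomials at $q^Kt^N=1$. This is the $S$-matrix of refined Chern--Simons theory \cite{AS}.
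\end{Remark}

\begin{Corollary}\label{cor}
Let $T={\rm diag}(\e(h_\lambda))$, which depends only on $r$. Then, as matrices of power series,
\[
\Sigma(r;p',\kappa')\ \propto\ T\,\Sigma(r;p'\kappa',\kappa')\,T\,\Sigma(r;p',p'\kappa')\,T .
\]
\end{Corollary}

\begin{proof}
Let $\chi[\omega',\omega]$ be the column vector of the $\chi_\lambda(x/\omega;\omega'/\omega,\eta/\omega,\gamma/\omega)$. Then $\chi[\omega'+\omega,\omega]=T\chi[\omega',\omega]$. By Theorem~\ref{thm}, $\chi[-\omega,\omega']$ is proportional to $\e(Kx^2/2\omega\omega')\,\sS\,\chi[\omega',\omega]$, with $\sS$ taken at $\e(\omega/\sigma),\e(\omega'/\sigma)$. Compare the direct passage from $[\tau,1]$ to $[-1,\tau]$ with the passage
\[
[\tau,1]\to[\tau+1,1]\to[-1,\tau+1]\to[\tau,\tau+1]\to[-\tau-1,\tau]\to[-1,\tau].
\]
The Gaussian factors agree because $\frac1{\tau+1}+\frac1{\tau(\tau+1)}=\frac1\tau$.
\end{proof}

\section{Proof of the transformation formula}

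Both sides of \eqref{main} are $W$-invariant theta functions of level $K$. By Proposition~\ref{prop:P}(b) there is therefore a unique meromorphic matrix $M$ on $\cD$ such that the left-hand side equals $\sum_\mu M_{\lambda\mu}\chi_\mu$. We compute $M$ for $\gamma=(m+1)\eta$ (Section~\ref{s:int}) and then for all $\gamma$ (Section~\ref{s:gen}).

\subsection{Integer couplings}\label{s:int}

Fix $m\ge1$. In the next three propositions $\sigma$ is a free parameter. For $\Im\tau>0>\Im\sigma$ let
\begin{equation}\label{g}
g(x,y;\tau,\sigma,\eta)=f(x,\tau|y,\sigma|\eta,-m\eta)\prod_{a\in R_+}\frac{(q^{-m}s^{-a};q)_m}{(1-s^{-a})^m(1-X^a)^m},
\end{equation}
and put $\dd_\tau(x)=\prod_{\alpha>0}{\rm dist}(\alpha\cdot x,\Z+\tau\Z)$.

\begin{Proposition}\label{prop:g}
There is a constant $c\in(0,1/mN)$, depending only on $N$ and $m$, such that \eqref{g} converges for $|\Im\eta|<c\Im\tau$. The sum is holomorphic in the parameters, also at $p=0$ and $\kappa=\infty$, and has the following properties.
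\begin{itemize}\itemsep=0pt
\item[\rm(G1)] It is $Q$-periodic in $x$ and in $y$, and $D(x;\tau)^mD(y;-\sigma)^mg$ is entire.
\item[\rm(G2)] For every root $\alpha$, $n\in\Z$ and $1\le k\le m$,
\[
g(x-k\eta\alpha,y)=(-1)^m\e\big(k(\alpha\cdot y+n\sigma)\big)g(x,y)\quad\text{if }\alpha\cdot x+n\tau\in k\eta+\Z .
\]
The same holds with the roles of $(x,\tau)$ and $(y,\sigma)$ exchanged.
\item[\rm(G3)] $|g|\le Ce^{\varepsilon(|x|+|y|)}(\dd_\tau(x)\dd_\sigma(y))^{-m}$, with $\varepsilon=O(|\eta|)$ for fixed $\tau,\sigma$.
\item[\rm(G4)] $g(wx,wy)=g(x+\tau\nu,y+\sigma\nu)=g(x,y)$ for $w\in W$ and $\nu\in Q$.
\end{itemize}
\end{Proposition}
\noindent(See Appendices~\ref{app:BA} and~\ref{app:g} for the proof.)

\smallskip
Assume in addition $\Im(\sigma/\tau)<0$, and define
\begin{gather*}
g_1(x,y)=g(x,y;\tau,\sigma,\eta),\qquad g_2(y,z)=g\Big(\frac y\sigma,-\frac z\sigma;\frac1\sigma,-\frac\tau\sigma,-\frac\eta\sigma\Big),\\
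g_3(x,z)=g\Big(\frac x\tau,\frac z\tau;-\frac1\tau,\frac\sigma\tau,\frac\eta\tau\Big),\qquad
\Theta(x;\tau,\eta)=D(x;\tau)^{-m}\prod_{\alpha>0}\prod_{k=-m}^m\vartheta(\alpha\cdot x+k\eta;\tau).
\end{gather*}
The weight $\cW(y)=D(y;-\sigma)^{m+1}/\Theta(y;-\sigma,\eta)$ is $W$-invariant and has periods $Q+\sigma Q$.

\begin{Proposition}\label{prop:three}
Suppose that $\eta$ satisfies the condition of Proposition~{\rm\ref{prop:g}} for $g_1,g_2,g_3$, that $\Im(\tau\sigma/\eta)<0$, and that $g_3\not\equiv0$. Put $y_*=(\sigma x+z)/\tau$. Then, for some $C$ independent of $x$ and $z$,
\begin{equation}\label{three}
\int_{\rho/N+\sigma\h_\R}g_1(x,y)\,g_2(y,z)\,\cW(y)\,\e\Big(-\frac{\tau(y-y_*)^2}{2\eta\sigma}\Big)\,dy=C\,g_3(x,z).
\end{equation}
\end{Proposition}
\noindent(See Appendix~\ref{app:three} for the proof. This is a higher-rank form of the modular three-term relation of \cite{FV2}.)

\smallskip
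Put $E(x,y)=\e\big(x\cdot y/\eta-\tau y^2/2\eta\sigma\big)g_1(x,y)$, and let $\hW$ act on $y$ as $W\ltimes\sigma Q$.

\begin{Proposition}\label{prop:weyl}
Let $\gamma=(m+1)\eta$ and $\Im\eta>0$. Suppose either that $\sigma$ is generic and $G=W$, or that $\sigma=-K\eta-N\gamma$, $\lambda\in P_K$ and $G=\hW$. Then, as formal series in $p$,
\begin{equation}\label{weyl}
\sum_{w\in G}\sgn(w)^{m+1}E(x,wy_\lambda)=Z\,\e\Big(-\frac{\tau y_\lambda^2}{2\eta\sigma}\Big)\frac{\Theta(x;\tau,\eta)}{D(y_\lambda;-\sigma)^m}\,\bP_\lambda(x;\tau,\sigma,\eta,\gamma).
\end{equation}
Here $Z$ is independent of $x$ and $\lambda$. Its constant term in $p$ is $\prod_{a\in R_+}(q^{-m}\e(-a(y_0));q)_m$ times a nonvanishing exponential, where $y_0=\gamma\rho$.
\end{Proposition}
\noindent(See Appendix~\ref{app:weyl} for the proof.)

\smallskip
We return to $\sigma=-K\eta-N\gamma$. The line $\gamma=(m+1)\eta$ is the slice $r=r_m=1/L$, where $L=K+N(m+1)$.

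\begin{Lemma}\label{lem:int}
There is a matrix $\Sigma^{(m)}(p',\kappa')$, holomorphic in the unit bidisc and with $\Sigma^{(m)}_{0\mu}(0,0)\ne0$, such that:

{\rm(a)} on the slice $r=r_m$ of $\cD$, the matrix $\Sigma^{(m)}$ is a scalar multiple of $M$;

{\rm(b)} any given Taylor coefficient of $\Sigma^{(m)}_{\lambda\mu}/\Sigma^{(m)}_{0\mu'}$ equals, for all large $m$, the corresponding coefficient of $\Sigma_{\lambda\mu}/\Sigma_{0\mu'}$ at $r=r_m$.
\end{Lemma}

\begin{proof}
We have $\sigma=-L\eta$. Put $E_2(y,z)=\e(y\cdot z/\eta\sigma)g_2(y,z)$ and
\[
U(y,z)=\sum_{w\in W}\sgn(w)^{m+1}E_2(y,wz),\qquad A(x,y)=\sum_{w\in\hW}\sgn(w)^{m+1}E(x,wy).
\]
Define
\[
\Sigma^{(m)}_{\lambda\mu}=U(y_\mu,y_\lambda)\,D(-y_\lambda/\sigma;\tau/\sigma)^m\,\frac{D(y_\mu/\sigma;1/\sigma)}{\Theta(y_\mu/\sigma;1/\sigma,\eta/\sigma)} .
\]
The number $\eta/\sigma=-1/L$ and the vectors $y_\mu/\sigma=-(\mu+(m+1)\rho)/L$ are real and fixed. By Proposition~\ref{prop:g}, $\Sigma^{(m)}$ is holomorphic in the unit bidisc.

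(b) Apply \eqref{weyl} with $G=W$ to $g_2$. It shows that the two ratios agree along the curve $t=q^{m+1}$ for generic $q$, where $q,t$ denote the parameters of $\bP_\lambda$ in \eqref{Sigma}. We need the point $q=\e(1/L)$ of this curve, which also lies on $q^Kt^N=1$. By \eqref{psik} and \eqref{b}, a given Taylor coefficient of $\bP_\lambda$ involves finitely many denominators $1-q^it^j$, with $0\le j\le N-1$ and $(i,j)\ne(0,0)$. For large $m$ we have $0<|i+(m+1)j|<L$ for all of them. So this coefficient is regular at the point in question, and its restrictions to the two curves agree there. The same count of exponents shows that $Z\ne0$ at $p'=\kappa'=0$, whence $\Sigma^{(m)}_{0\mu}(0,0)\ne0$.

(a) By analytic continuation we may take $\eta$ small and $(\tau,\eta)$ generic. Let a tilde denote the substitution that turns $g_1$ into $g_3$. The series $Z$ and $\tilde Z$ in \eqref{weyl} for $G=\hW$ converge for small nome and continue meromorphically, because all other factors do. They are generically finite and nonzero, so $g_3\not\equiv0$ and Proposition~\ref{prop:three} applies. After expanding the square, \eqref{three} reads
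\begin{equation}\label{three2}
\int_{\rho/N+\sigma\h_\R}E(x,y)E_2(y,z)\cW(y)\,dy=C\,\e(\sigma x^2/2\eta\tau)\,\tilde E(x,z).
\end{equation}

Let $z=y_\lambda\in\eta P$. By (G1) and (G4), $U(wy,z)=\sgn(w)^{m+1}U(y,z)$ for all $w\in\hW$. By (G2), the reflection $w_a$ multiplies $E(x,y)$ and $E_2(y,z)$ by $(-1)^m$ at points with $a(y)=k\eta$, $1\le|k|\le m$. Hence $U$ and $A$ vanish on these hyperplanes. The poles of $\cW$ there are simple, since $L>2m$. On a wall $a(y)=0$ the product $U\cW$ vanishes to order at least $m$, and hence to order $m+1$ by parity. Therefore $EU\cW$ is holomorphic in the tube $\{\xi+\sigma\h_\R\mid\xi\in\h_\R,\ |\alpha\cdot\xi|<1\text{ for all }\alpha\}$ and vanishes on the walls.

Sum \eqref{three2} over the $\hW$-orbit of $z$ with signs $\sgn(w)^{m+1}$. We have $E_2(y,z+\sigma\nu)=\e(y\cdot\nu/\eta)E_2(y,z)$, so the left-hand side becomes $\sum_{\nu\in Q}\int EU\cW\,\e(y\cdot\nu/\eta)\,dy$. Move the contour to $\sigma\h_\R=\eta\h_\R$, where the integrand has Gaussian decay. Poisson summation gives a constant times $\sum_{y\in\eta P}EU\cW$.

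In this sum the walls contribute nothing, and the orbit of a regular point $y$ contributes $A(x,y)(U\cW)(y)$. Since $A$ vanishes where $a(y)=k\eta$ with $1\le|k|\le m$, only the orbits of the $y_\mu$ with $\mu\in P_K$ remain. Thus
\[
\sum_{\mu\in P_K}A(x,y_\mu)\,U(y_\mu,y_\lambda)\,\cW(y_\mu)=C\,\e(\sigma x^2/2\eta\tau)\,\tilde A(x,y_\lambda).
\]
Insert \eqref{weyl} for $A$ and $\tilde A$. By \eqref{theta},
\begin{gather*}
\cW(y)\propto\frac{D(y/\sigma;1/\sigma)^{m+1}}{\Theta(y/\sigma;1/\sigma,\eta/\sigma)},\qquad
\frac{\Theta(x/\tau;-1/\tau,\eta/\tau)}{\Theta(x;\tau,\eta)}\propto\e\Big(\frac{(m+1)Nx^2}{2\tau}\Big),\\
\frac{D(y/\sigma;1/\sigma)}{D(y;-\sigma)}\propto\e\Big(-\frac{Ny^2}{2\sigma}\Big),\qquad
\frac{D(-z/\sigma;\tau/\sigma)}{D(z/\tau;-\sigma/\tau)}\propto\e\Big(-\frac{Nz^2}{2\sigma\tau}\Big).
\end{gather*}
Since $h_\mu=-(y_\mu^2-y_0^2)/2\eta\sigma$ and $m\eta=\gamma-\eta$, the Gaussians in $y_\mu$ and $y_\lambda$ are exactly those in the definitions of $\chi_\mu$ and $\tilde\chi_\lambda$. The Gaussians in $x$ combine to $\e(-Kx^2/2\tau)$. We obtain $\sum_\mu\Sigma^{(m)}_{\lambda\mu}\chi_\mu=C\,\e(-Kx^2/2\tau)\tilde\chi_\lambda$, which is (a).
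\end{proof}

\subsection{General couplings}\label{s:gen}

\begin{proof}[Proof of Theorem~\ref{thm}]
We use the coordinates $r$, $u=1/\sigma$, $v=\tau/\sigma$. Thus $\tau=v/u$, $\eta=-r/u$, $\gamma=-(1-Kr)/Nu$, and $p'=\e(u)$, $\kappa'=\e(v)$.

\smallskip\noindent{\bf Step 1: a region without poles.}
Choose $\tau_0$ such that the $P^0_\mu(\,\cdot\,;\tau_0)$ are linearly independent and $P^0_0(\,\cdot\,;-1/\tau_0)\ne0$. This excludes only a discrete set, as one sees by letting the nome tend to $0$. Choose $\mu'$ such that $P^0_{\mu'}$ occurs in the expansion of $\e(-Kx^2/2\tau_0)P_0^0(x/\tau_0;-1/\tau_0)$, and put $F=M_{\lambda\mu}/M_{0\mu'}$. Fix $\sigma_0$ with $\Im\sigma_0<0$ and $\Im(\sigma_0/\tau_0)<0$, and let
\[
B_l=\{(u,v)\mid |u-l/\sigma_0|<2,\ |v-l\tau_0/\sigma_0|<2\}\qquad(l\in\R,\ l\ge l_0).
\]
Take $l_0$ large and $r$ small. On all $B_l$ the modulus $\tau$ is then close to $\tau_0$, and $\gamma$, $\gamma/\tau$ are bounded and lie in closed subsectors of the upper half-plane. Proposition~\ref{prop:P}(c) and (d) now give, respectively:
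\begin{itemize}\itemsep=0pt
\item[(i)] $F$ is holomorphic on $\{|r|<r_*\}\times B_{l_0}$ for some $r_*>0$;
\item[(ii)] for all large $m$, $F$ is holomorphic on $\{r_m\}\times\bigcup_{l\ge l_0}B_l$.
\end{itemize}

\noindent{\bf Step 2: the slices $r=r_m$.}
By Lemma~\ref{lem:int}(a), $F=\Sigma^{(m)}_{\lambda\mu}/\Sigma^{(m)}_{0\mu'}$ for $r=r_m$. In particular $F$ is $1$-periodic in $u$ and $v$ there. By (ii), this ratio has no poles on a connected Reinhardt domain in the variables $(p',\kappa')$. The domain contains the tori lying under $B_{l_0}$, as well as tori arbitrarily close to the origin. The ratio is holomorphic at the origin, so its Laurent series on this domain is its Taylor series.

\smallskip\noindent{\bf Step 3: small $r$.}
Since $r_m\to0$, property (i) and the identity theorem show that $F$ is $1$-periodic in $u$ and $v$ for all $|r|<r_*$. Hence it has a Laurent expansion $\sum F_{ij}(r)p'^i\kappa'^j$ with holomorphic coefficients. If $i<0$ or $j<0$, then $F_{ij}(r_m)=0$ for large $m$ by Step~2, so $F_{ij}=0$. If $i,j\ge0$, then by Lemma~\ref{lem:int}(b) $F_{ij}$ agrees with the corresponding coefficient of $\Sigma_{\lambda\mu}/\Sigma_{0\mu'}$ at $r_m$ for large $m$. That coefficient is meromorphic at $r=0$, so the two agree identically.

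Thus $\Sigma_{\lambda\mu}/\Sigma_{0\mu'}$ converges near $(r,p',\kappa')=0$. The points of $\cD$ lying over a polydisc around this point form a connected set, so the sum equals $F$ at all of them. The ratio $\Sigma_{00}/\Sigma_{0\mu'}$ does not vanish at the origin. Therefore $C=M_{00}$ and $\sS=M/M_{00}$ satisfy \eqref{main}, and \eqref{main2} holds for small $r,p',\kappa'$.

\smallskip\noindent{\bf Step 4: all $r$.}
For $r\in\cR$ the slice of $\cD$ is given by $\arg u<\arg v$, with both arguments in a nonempty open interval $I_r\subset(0,\pi)$. For fixed $\Im u$ and $\Im v$ the admissible real parts form a convex set. If $\Im u$ and $\Im v$ exceed a suitable continuous function of $r$, this set contains a square of side $3$ that varies continuously. By analytic continuation from Step~3, $\sS$ is $1$-periodic in $u$ and $v$ on the union of these squares. It therefore defines a meromorphic function on a set
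\[
\{(r,p',\kappa')\mid r\in\cR,\ 0<|p'|,|\kappa'|<\epsilon(r)\}.
\]
This function agrees with $\sS$ on the whole part of $\cD$ above that set, which is connected.

By Step~3 the function extends across $p'=0$ and $\kappa'=0$ for small $r$. We now use Levi's extension theorem \cite[Chapter~1]{Siu}: a meromorphic function on the complement of an irreducible hypersurface which extends meromorphically across one of its points extends across all of it. So our function is meromorphic in a neighbourhood of $\cR\times\{(0,0)\}$. Its polar set does not contain $\cR\times\{(0,0)\}$, and hence meets it in a discrete set. At all other points its Taylor coefficients are those of $\Sigma_{\lambda\mu}/\Sigma_{00}$, by analytic continuation in $r$.
\end{proof}

\section{Final remarks}

The scalar $C$ in \eqref{main} remains to be evaluated. For $N=2$ and $t=q^2$ the corresponding factor is computed in \cite{FV3}. For general $t$ we expect an expression in terms of multiple elliptic gamma functions.

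Shiraishi \cite{S} expects the $P_\lambda$ to agree, up to normalization, with the traces of intertwiners in \cite{EK}. We have neither used nor proved this.

It would also be interesting to remove the integrality of the level while keeping $t$ arbitrary. Our method does not apply there, since for general $y$ and $\sigma$ the poles of $f$ accumulate at $q=1$.

\appendix

\section{Symmetries of the series}

\subsection{A trace formula}\label{app:trace}

Consider $\Phi_n$ with indices $-JN<i\le N$, so that $n=(J+1)N$. Separating the last $N$ columns of $\theta$ gives
\begin{equation}\label{skew}
\Phi_n(x|y)=\sum_{y^*}B(y,y^*|x_1,\dots,x_N)\,\Phi_{n-N}(x|y^*),\qquad y_i^*\in y_i-\eta\Z_{\ge0}.
\end{equation}
The functions $\Phi_{n-N}(\,\cdot\,|y^*)$ do not involve $x_1,\dots,x_N$. They are linearly independent, as their leading terms show.

In the series $f$, row $0$ is determined by row $N$ through $y^{(0)}_i=y^{(N)}_{i+N}-\sigma$, and the power of $p$ is $d=\sum_id_{Ni}$. Since $d_{Ni}\le d_{0i}=d_{N,i+N}$, we have $d_{Ni}=0$ for $i\le N-Nd$. Choosing $J\ge d$ in each order, we get
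\begin{equation}\label{trace}
\e\big(x\cdot(y-\gamma\rho)/\eta\big)f=\sum_{d\ge0}p^d\sum_{y^{(N)}}B\big(y^{(N)},y^{(0)}|x_1,\dots,x_N\big),
\end{equation}
where the inner sum is finite.

\subsection{The case $t=q^{-m}$}\label{app:BA}

Let $t=q^{-m}$ and $\Im\sigma<0$, and define
\[
\Psi(\hx,\hy)=c(\hy)\,\e\big((\hx,\hy)/\eta+m(\hat\rho,\hx)\big)f,\qquad
c(\hy)=\e(-m(\hat\rho,\hy))\prod_{a\in R_+}(q^{-m}s^{-a};q)_m .
\]
For a simple root $a$ and $S=s^a$ we have
\begin{equation}\label{cratio}
c(w_a\hy)/c(\hy)=S^m(q/S;q)_m/(qS;q)_m .
\end{equation}
Since $\theta_{ik}\le m$, the support of $f$ lies in $\Pi=\sum_{a\in R_+}[0,m]a+\R_{\ge0}\delta$. If $\beta\in\Pi$ has degree $d$ in $p$, its component in $\h$ is therefore $O(\sqrt d+1)$, and
\begin{equation}\label{parab}
\hgt\beta\le Nd+O(\sqrt d+1).
\end{equation}
In particular the exponents of $\Psi$ in any coset of $\Z a$, called an $a$-string, are finite in number.

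We call a formal sum $\sum h_\xi\e((\xi,\hx))$ \emph{resonant at $a$} if
\begin{equation}\label{res}
\sum_{\xi\in\text{string}}h_\xi\sin\big(\pi k\eta(a,\xi)\big)=0\qquad(1\le k\le m)
\end{equation}
for every $a$-string. This says that each string is unchanged by $w_a$ at points where $a(x)=k\eta$.

\begin{Lemma}\label{lem:BA}
{\rm(a)} $\Psi(w\hx,w\hy)=\Psi(\hx,\hy)$ for $w\in\hW$, and $\Psi$ is resonant in $\hx$ at every real root.

{\rm(b)} The coefficients $c\,f_\beta$ are entire in $y$.

{\rm(c)} $\Psi(\hx,w_a\hy)=\Psi(\hx,\hy)$ if $a(y)=k\eta$ with $1\le|k|\le m$.
\end{Lemma}

\begin{proof}
We may take $\sigma$ and $\eta$ generic.

(a) Let $w\in W$ act simultaneously on each block of $N$ consecutive indices in \eqref{skew}. By (F2) and linear independence, $B\,\Delta_n(y)/\Delta_{n-N}(y^*)$ is invariant under this action, and is resonant in $x_1,\dots,x_N$. In \eqref{trace}, the ratio $\Delta_n(y^{(N)})/\Delta_{n-N}(y^{(0)})$ consists of the factors of $\Delta_n$ that involve the lowest block. In that block all $d_{Ni}$ vanish, so the ratio is $\Delta_N(y)$ times an invariant factor. Hence $\Delta_N(y)$ times \eqref{trace} is $W$-invariant and resonant. As $\Delta_N$ also satisfies \eqref{cratio}, the assertions follow for $a_1,\dots,a_{N-1}$. They follow for $a_N$ by the cyclic symmetry, and then for all real roots by invariance.

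(b) By Lemma~\ref{lem:poles}, poles can lie only on hyperplanes $a(y)+k\eta\in\Z$ with $a\in R_+$ and $k\ge1$. The reflection $w_a$ maps such a hyperplane to one of the form $a(y)-k\eta\in\Z$, on which all coefficients are regular. Now use (a).

(c) By (a) and the symmetry $y\leftrightarrow w_ay$, we may assume that $a$ is simple and that $y$ is a generic point with $a(y)=-k\eta$, $1\le k\le m$. Suppose that $H=\Psi(\hx,\hy)-\Psi(\hx,w_a\hy)$ is nonzero. It is resonant at all real roots, and by (a) it is antisymmetric under $w_a$. Write $H=\e((\hx,\hy)/\eta+m(\hat\rho,\hx))\sum h_\beta X^\beta$. The support lies in $\Pi\cup(\Pi+ka)$.

We first bound the lengths of strings. The quotient $\sin(k\phi)/\sin\phi$ is a polynomial of degree $k-1$ in $\cos\phi$, so \eqref{res} is a Vandermonde system. For $b\ne\pm a$ the number $b(y)$ is generic, and each nonzero $b$-string has at least $m+1$ terms. For $b=a$ the terms come in pairs by antisymmetry, and each nonzero string has at least $m+1$ pairs. Thus nonzero strings have length at least $m$ and $2m+1$, respectively.

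Now use a Newton polytope argument, as in \cite{C}. On the affine space of real linear forms $\ell$ on the root lattice with $\ell(\delta)=1$, let $\nu(\ell)=\min\{\ell(\beta)\mid h_\beta\ne0\}$. This function is finite, concave and locally piecewise linear. On a wall $\ell(b)=0$ the minimum is attained on a whole $b$-string, so the slope of $\nu$ drops there by at least the length of that string. Consequently
\[
\nu(\ell)-m\sum_{b\in R_+}\min(0,\ell(b))-(m+1)\min(0,\ell(a))
\]
is concave. By the bound on the support it is at least $(m+1-k)\max(0,-\ell(a))$. It is therefore nonnegative and unbounded. This is impossible, because a concave function on an affine space that is bounded below is constant.
\end{proof}

The functions $\hat D(\hx)=\e((\hat\rho,\hx))\prod_{R_+}(1-X^a)$ and $\check D(\hy)=\e(-(\hat\rho,\hy))\prod_{R_+}(1-s^{-a})$ are antisymmetric under $\hW$. For $\dot x=\dot y=0$ they are constant multiples of $D(x;\tau)$ and $D(y;-\sigma)$. By \eqref{g},
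\begin{equation}\label{Psig}
\Psi=\hat D(\hx)^m\check D(\hy)^m\,\e((\hx,\hy)/\eta)\,g ,
\end{equation}
and $g$ is $P$-periodic in $x$ and $y$. Hence Lemma~\ref{lem:BA} gives (G1), (G2) and (G4) once convergence is known.

\section{Estimates}

\subsection{Proof of Proposition~\ref{prop:g}}\label{app:g}

Call $y$ \emph{good} if $|\Im a(y)|\ge\epsilon_0$ for all $a\in R_+$. We choose $\epsilon_0$ so small that for every $y$ there are $l_\pm\in[1,2]$ for which $y\pm{\rm i}l_\pm\rho$ are good. Let $y$ be good and $n=\hgt\beta$.

Suppose first that $|q|=1$. The factors \eqref{factor} with $j=i$ combine into $q$-binomial coefficients of modulus at most $2^m$. Each other factor is at most $1+C\min(|s_j/s_i|,|s_i/s_j|)$, and the sum of these minima over $j$ is bounded independently of $y$. So each term is at most $C^{\sum\theta_{ik}}$, the sum being over one period. As $\sum\theta_{ik}=O(\sqrt n)$, we get $|f_\beta|\le e^{C\sqrt n}$.

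For general $q$, consider
\[
f_\beta\prod_{a\in R_+,\ \hgt a\le n}\frac{(q^{-m}s^{-a};q)_m}{(1-s^{-a})^m}.
\]
By Lemmas~\ref{lem:poles} and~\ref{lem:BA}(b) this is a Laurent polynomial in $q$. (There are no poles at roots of unity, since the factors with $j=i$ are Laurent polynomials.) By \eqref{factor} its degree in $q^{\pm1}$ is at most $C_1n$, where $C_1$ depends only on $N$ and $m$. It is bounded by $e^{C\sqrt n}$ on the unit circle, and hence by $e^{C\sqrt n+2\pi C_1n|\Im\eta|}$ everywhere.

The product over the remaining roots is at most $Ce^{C|\Im\eta||y|}$, because only $O(1+|y|)$ roots have $|s^{-a}|>1$. By \eqref{parab} the series therefore converges locally uniformly in $x$ if $C_1N|\Im\eta|<\Im\tau$. For $x$ in a compact set it is $O(e^{C|\Im\eta||y|})$.

For arbitrary $y$, apply the maximum principle to each coefficient at $y+\zeta\rho$, on the strip $-l_-\le\Im\zeta\le l_+$, where it is $1$-periodic. The poles in the strip are cleared by a bounded number of factors $(1-s^{a})^m$. This proves convergence, and it proves (G3) for $x$ in a compact set. The general case of (G3) follows from (G1) and (G4). For bounded $y$ all estimates are uniform as $\kappa\to\infty$. \qed

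\subsection{Proof of Proposition~\ref{prop:P}}\label{app:P}

Let $\lambda\in P_K$ and $\sigma=-K\eta-N\gamma$. Put $\lambda_{i+N}=\lambda_i-K$ and $\nu^{(k)}_i=\lambda_i-d_{ki}$, so that $\nu^{(k+N)}_{i+N}=\nu^{(k)}_i-K$. Take $q,t$ generic. If $\nu^{(k)}_i\ge\nu^{(k)}_{i+1}$, the factor $j=i+1$ of $\psi_k$ vanishes unless $\nu^{(k-1)}_i\ge\nu^{(k)}_{i+1}$. By descending induction on $k$, the rows of every nonzero term interlace.

By (F1), the functions $B$ that contribute to \eqref{trace} are then skew Macdonald polynomials, and so they are symmetric. Together with the cyclic symmetry, this shows that $\e(K\dot x)P_\lambda$ is $\hW$-invariant. As for characters \cite[Proposition~11.4]{Kac}, it follows that \eqref{parab} holds on the support. The $W$-symmetry holds at $\kappa=q^{-K}t^{-N}$ for all large $K$, and hence for generic $\kappa$. With \eqref{factor} this proves (a).

We have $\nu^{(k-1)}_j\ge\nu^{(k)}_{j+1}\ge\dots\ge\nu^{(k-1+N)}_{j+N}=\nu^{(k-1)}_j-K$. So in \eqref{branch} we have $g\le K$, and $a$ takes at most $K$ values for each $l$. Let $n=\hgt\beta\ge2$. The expression \eqref{branch} is at most $n^C$ in each of the following two cases.
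\begin{itemize}\itemsep=0pt
\item If $|q|\le1$ and $|t|\le t_0<1$, because then $b(a,l)^{\pm1}=1+O(t_0^l)$.
\item If $0\le\eta/\gamma\le1$ and $\gamma$ is bounded in a closed subsector. Then $|b(a,l)^{\pm1}-1|\le C|\gamma|/(l\Im\gamma)\le C/l$, and $(t;q)_g/(q^\theta t;q)_g$ is bounded.
\end{itemize}
In both cases
\begin{equation}\label{sub}
|f_\beta|\le\exp(C\sqrt n\log n).
\end{equation}
This proves convergence in (b), and $\hW$-invariance gives the theta property. The space of such theta functions has dimension $|P_K|$ \cite{KP}. At $p=0$ the $P_\lambda$ are Macdonald polynomials, so they form a basis for small $p$. This proves (b).

As $\eta/\gamma\to0$, the expression \eqref{branch} tends to $\binom{\theta+g}g$ uniformly in $\gamma$. By dominated convergence this gives (d), with a limit independent of $\gamma$.

For (c) we must cross $|q|=1$, beyond which single terms have poles. By Lemma~\ref{lem:poles}, the denominator of $f_\beta(q,t)$ divides a product of monomials, factors $1-q^k$, and factors $1-q^jt^h$ with $h\ge1$ and $j\le Kh$. By \eqref{branch}, $f_\beta$ is regular for $|q|\le1$, $|t|<1$. So only the last kind of factor is needed, with $0\le j\le Kh$.

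Give $q$ the weight $1$ and $t$ the weight $-K$. The denominator then has constant term $1$ and involves only monomials of weight at most $0$. By \eqref{factor}, the weighted degree of $f_\beta$ is at most $2(K+1)n$. It follows that $f_\beta=\sum_{j\ge0}c_j(q)t^j$, where $c_j$ is a polynomial of degree at most $2(K+1)n+Kj$. By \eqref{sub} and Cauchy's estimate on $|t|=t_0$, for $|q|\le R$ with $R\ge1$ we get
\[
|c_j(q)|\le\exp(C\sqrt n\log n)\;t_0^{-j}\,R^{2(K+1)n+Kj}.
\]
Choose $t_0>|t|$, and take $R>1$ so close to $1$ that $R^K|t|<t_0$ and $R^{2(K+1)N}|p|<1$. By \eqref{parab}, the series for $P_\lambda$ then converges uniformly for $|q|\le R$. \qed

\section{Proof of Proposition~\ref{prop:three}}\label{app:three}

\subsection{Uniqueness}

\begin{Lemma}\label{lem:uniq}
Fix $\tau$ and $\sigma$. There are $\varepsilon,\eta_0>0$ such that, for $0<|\eta|<\eta_0$, the functions satisfying {\rm(G1)--(G3)} with this $\varepsilon$ form a space of dimension at most one.
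\end{Lemma}

\begin{proof}
Choose $\varepsilon$ so small that every entire $Q\times Q$-periodic function satisfying (G3) is constant. Let $\|g\|$ be the best constant $C$ in (G3). If the lemma fails, there are $\eta_j\to0$ and solutions $g_j$ with $\|g_j\|=1$ that vanish at a fixed point off the poles.

Choose $\xi_j\in Q+\tau Q$ and $\zeta_j\in Q+\sigma Q$ such that the supremum defining $\|g_j\|$ is attained, up to a factor $2$, within bounded distance of $(\xi_j,\zeta_j)$. Put
\[
h_j(x,y)=e^{-\varepsilon(|\xi_j|+|\zeta_j|)}g_j(x+\xi_j,y+\zeta_j).
\]
Then $\|h_j\|\le1$. By Montel's theorem a subsequence converges to a function $h\ne0$ satisfying (G1) and (G3).

We claim that $h$ has no poles. Take a generic point of a hyperplane $\alpha\cdot x\in\Z+\tau\Z$ and a generic $y$. On the line through this point in the direction $\alpha$, write $h_j=H_j(z)/z^m$, where $z$ is the increment of $\alpha\cdot x$. Property (G2) becomes
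\[
H_j(-k\eta_j)=\omega_j^kH_j(k\eta_j)\quad(1\le k\le m),\qquad \omega_j=\e(\alpha\cdot y+n_j\sigma),\quad n_j\in\Z .
\]
Along a subsequence, $\omega_j$ is constant or tends to $0$ or $\infty$. Consider the matrices with entries $((-k)^i-\omega_j^kk^i)/(1+|\omega_j|^k)$, where $1\le k\le m$ and $0\le i<m$. In the last two cases they approach Vandermonde matrices with rescaled rows. In the first case they are invertible because $y$ is generic. So their inverses are bounded. The Taylor coefficients $H_{j,i}$ with $i<m$ therefore satisfy $H_{j,i}\eta_j^i=O(\eta_j^m)$, and they tend to $0$. The same argument applies in $y$.

Thus $h$ is a nonzero constant. If $(\xi_j,\zeta_j)$ has a bounded subsequence, then $h$ has a zero, a contradiction. Otherwise, say $|\xi_j|\to\infty$ and $\xi_j/|\xi_j|\to\xi$. Then $h$ satisfies (G3) with $|x|$ replaced by $\Re(x\cdot\bar\xi)$. Letting $x\to\infty$ in the direction $-\xi$, away from the poles, gives $h=0$. This is again a contradiction.
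\end{proof}

\subsection{The integral}

Let $I(x,z)$ be the left-hand side of \eqref{three}, and $\Gamma$ the Gaussian in it. For fixed $\tau,\sigma$, the admissible $\eta$ form a convex open set with $0$ on its boundary. Since $c<1/mN$, the contour stays away from the poles, and $I$ is holomorphic in $\eta$. It is therefore enough to prove $I(x,z)g_3(x',z')=I(x',z')g_3(x,z)$ for small $\eta$. We do this by showing that $I$, as a function of $x/\tau$ and $z/\tau$, satisfies the conditions of Lemma~\ref{lem:uniq} for the parameters of $g_3$.

By (G2), shifting one variable by $-k\eta\alpha$ on one of the following hyperplanes multiplies the functions by $(-1)^m$ times the listed factors ($n,l\in\Z$):
\[
\begin{array}{l|ll}
\alpha\cdot x+n\tau+l=k\eta& g_1:\ \e(k(\alpha\cdot y+n\sigma))& g_3:\ \e(k(\alpha\cdot z-l\sigma)/\tau)\\[2pt]
\alpha\cdot y+n\sigma+l=k\eta& g_1:\ \e(k(\alpha\cdot x+n\tau))& g_2:\ \e(k(\alpha\cdot z+l\tau)/\sigma)\\[2pt]
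\alpha\cdot z+n\tau+l\sigma=k\eta& g_2:\ \e(k(\alpha\cdot y+n)/\sigma)& g_3:\ \e(k(\alpha\cdot x-l)/\tau)
\end{array}
\]
The three shifts multiply $\Gamma$, respectively, by
\begin{gather*}
\e\big(-k\alpha\cdot(y-y_*)-k^2\eta\sigma/\tau\big),\qquad \e\big(k\tau(\alpha\cdot(y-y_*)-k\eta)/\sigma\big),\\
\e\big(-k\alpha\cdot(y-y_*)/\sigma-k^2\eta/\sigma\tau\big).
\end{gather*}
Insert $y_*=(\sigma x+z)/\tau$. In the first and third rows, $g_1g_2\Gamma$ acquires the same factor as $g_3$, independently of $y$. This proves (G2) for $I$. In the second row, $g_1g_2\Gamma$ is unchanged.

Next we vary the contour $\xi+\sigma\h_\R$, with $\xi\in\h_\R$. The zeros of $\cW$ cancel the poles of $g_1g_2$ in $y$. So the integrand has only the simple poles $\alpha\cdot y+n\sigma+l=\pm k\eta$ of $\cW$. For small $\eta$ the contour meets these only if $\xi$ is close to a wall $\alpha\cdot\xi\in\Z$.

Cross one wall at a time, moving in the direction $\alpha$ and staying away from the other walls. With the component of $y$ orthogonal to $\alpha$ fixed, the integral over $\alpha\cdot y$ changes by the residues at the points $-n\sigma-l\pm k\eta$. The two points of each pair are exchanged by an affine reflection that preserves $\cW$, so the residues of $\cW$ there are opposite. By the second row of the table, $g_1g_2\Gamma$ takes equal values at the two points. Hence the residues cancel, and the contour may be translated by any $\nu\in Q$.

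By (G1) and (G4), the integrand is invariant under
\[
(x,y,z)\mapsto(x+\tau\nu,y+\sigma\nu,z)\qquad\text{and}\qquad(x,y,z)\mapsto(x,y+\nu,z+\tau\nu).
\]
So $I$ is $\tau Q$-periodic in $x$ and $z$. Its poles are those of $g_1$ in $x$ and of $g_2$ in $z$. This gives (G1).

Finally, translate the contour so that it passes within bounded distance of $y_*$. The bounds (G3) for $g_1$ and $g_2$ then give (G3) for $I$, with $\varepsilon=O(|\eta|)$. Lemma~\ref{lem:uniq} completes the proof. \qed

\section{Proof of Proposition~\ref{prop:weyl}}\label{app:weyl}

\subsection{Residues for general $t$}

Let $|q|<1$, and write $f(y;t)$ for $f$. With $S=\e(z)$ put
\[
\varrho(z)=\e(\gamma z/\eta)\frac{(tS;q)_\infty(1/S;q)_\infty}{(S;q)_\infty(t/S;q)_\infty},\qquad
\varrho_w(y)=\prod_{b\in R_+,\ wb<0}\varrho(b(y)).
\]
Since $\varrho(z)\varrho(-z)=1$, we have $\varrho_{w'w}(y)=\varrho_{w'}(wy)\varrho_w(y)$. Comparison with \eqref{cratio} gives
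\begin{equation}\label{rhoc}
\varrho_w(y)=\sgn(w)\,c(w\hy)/c(\hy)\qquad\text{for }\gamma=(m+1)\eta .
\end{equation}

\begin{Lemma}\label{lem:res}
Let $a\in R_+$ and $k\ge1$. Along the hyperplane $a(y)=-k\eta$, the series $f(y;t)$ has at most a simple pole, and
\[
\operatorname{Res}f(y;t)=-\big(\operatorname{Res}\varrho_{w_a}(y)\big)X^{ka}f(w_ay;t).
\]
Moreover, $\operatorname{Res}\varrho_{w_a}$ is a Laurent polynomial in $t$ that is invariant under $t\mapsto q/t$.
\end{Lemma}

\begin{proof}
The roots $b\ne a$ in $\varrho_{w_a}$ come in pairs $b$, $b'=-w_ab$. On the hyperplane $b'(y)=-b(y)-j\eta$, where $j=k(a,b)>0$. The last assertion now follows from
\[
\varrho(z)\varrho(-z-j\eta)=\frac{(tS;q)_j(qS/t;q)_j}{(S;q)_j(qS;q)_j},\qquad
\lim_{z\to-k\eta}(1-q^kS)\varrho(z)=\frac{(t;q)_k(q/t;q)_k}{(q;q)_k(q;q)_{k-1}} .
\]
For $t=q^{-m'}$ with $m'\ge k$, the first two assertions follow from Lemma~\ref{lem:BA}(b),(c), from \eqref{rhoc}, and from this invariance. Each coefficient of $f$ is a Laurent polynomial in $t$, so they hold for all $t$.
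\end{proof}

\begin{Lemma}\label{lem:ratio}
The series $F=f(y;t)/f(y;q/t)$ does not depend on $y$.
\end{Lemma}

\begin{proof}
Take $\kappa$ generic, let $F$ be the ratio at one generic point $y'$, and put $H=f(y;t)-Ff(y;q/t)$. Then $H$ satisfies the residue relation of Lemma~\ref{lem:res}. Suppose $H\ne0$, and let $H_\beta$ be a nonzero coefficient of minimal height. By that relation and Lemma~\ref{lem:poles}, $H_\beta$ has no poles in $s$, so it is a Laurent polynomial in $s$. By \eqref{factor} it is bounded at infinity along generic one-parameter subgroups, so it is constant. It vanishes at $y'$, a contradiction.
\end{proof}

\subsection{Summation over the Weyl group}

Let $\hy_\lambda=(y_\lambda,\sigma,0)$, and consider
\[
\Lambda=\sum_{w\in G}\varrho_w(y)\,\e\big((\hx,w\hy)/\eta\big)f(wy;t)
\]
for $(\hy,\gamma)$ near the point $\hy=\hy_\lambda$, $\gamma=(m+1)\eta$. If $G=W$ we keep $\sigma$ fixed. Group the terms according to the value of the exponent $w\hy/\eta+\beta$ at this point. Each group is a finite sum.

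The only polar divisors through the point are hyperplanes $b(y)=-k_b\eta$, where $b$ is a positive root of $G$ and $k_b\ge m+1$. If $wb>0$, the terms $w$ and $ww_b$ of $\Lambda$ add up to $\varrho_w(y)$ times an expression that is regular along this hyperplane, by Lemma~\ref{lem:res} with $a=wb$. So each group is holomorphic near the point. We evaluate $\Lambda$ there in two ways.

First let $y=\eta\lambda+\gamma\rho$ with $\gamma$ generic, and with $\sigma=-K\eta-N\gamma$ if $G=\hW$. For $w\ne1$ the product $\varrho_w$ contains a factor $\varrho(a_i(y))$ with $a_i(y)\in-\gamma-\eta\Z_{\ge0}$, and this factor vanishes. So only $w=1$ contributes. Second, let $\gamma=(m+1)\eta$ with $y$ generic, and use \eqref{rhoc} and Lemma~\ref{lem:ratio}. Comparing the two limits at $\dot x=0$, we obtain
\begin{equation}\label{pre}
P_\lambda(x)=F'\,\frac{\sum_{w\in G}\sgn(w)\Psi(\hx,w\hy_\lambda)}{c(\hy_\lambda)\,D_m(x)},
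\end{equation}
where
\[
D_m(x)=\e((2m+1)\rho\cdot x)\prod_{a\in R_+}\prod_{j=-m}^m(1-q^jX^a),\qquad F'=F\,\e(-(2m+1)\rho\cdot x)D_m(x).
\]

The series $F'$ does not depend on $x$. To see this, take $G=W$ and $\lambda=0$. The numerator in \eqref{pre} is antisymmetric and resonant, so each of its coefficients in $p$ is divisible by $D_m|_{p=0}$. The fraction in \eqref{pre} is therefore $1+O(p)$, and its coefficients are symmetric Laurent polynomials. The same is true of $P_0$ by Proposition~\ref{prop:P}(a), and hence of $F'$. Since $F$ does not depend on $y$, the series $F'$ is also invariant under the cyclic shift. So its support is a $\hW$-invariant subset of the positive cone, and such a subset lies in $\Z\delta$. Thus $F'=1+O(p)$ is a series in $p$ alone.

Finally, insert \eqref{Psig} into \eqref{pre}. Invariance of $(\hy,\hy)$ under $\hW$ gives
\[
(\hx,w\hy_\lambda)=x\cdot wy_\lambda-\tau\big((wy_\lambda)^2-y_\lambda^2\big)/2\sigma .
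\]
We also have $D_m/\hat D^m\propto\Theta(x;\tau,\eta)$, and by \eqref{b}, $c(\hy_\lambda)/c(\hy_0)=b_\lambda$. This gives \eqref{weyl}, with $Z$ equal to $c(\hy_0)/F'$ times a nonvanishing exponential. \qed

\end{document}
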